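# Strong local uniqueness at the capacity scale for the vacant set of random interlacements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goswami, Rodriguez and Shulzhenko proved that the vacant set of random interlacements on $\mathbb Z^d$, $d\ge3$, has strong local uniqueness at every level $u<u_*$. We show that the components of the set where this property fails have exponential tails in *capacity*. The same follows for finite vacant clusters at every $u\ne u_*$, and in dimension three we find the exact rate, $(\sqrt u-\sqrt{u_*})^2$. We deduce that the volume of a finite cluster has tail $\exp(-\Theta(n^{1-2/d}))$ and that the percolation function is analytic on $[0,u_*)$. We also show that the second largest vacant component of random walk on the torus of side $N$ has volume of order $(\log N)^{d/(d-2)}$ throughout the supercritical phase.

## 1. Introduction

Let $\mathcal V^u\subset\mathbb Z^d$, $d\geq 3$, be the vacant set of random interlacements at level $u$ [13]. Let $\mathcal C^u$ be the cluster of the origin, $\theta(u)=\mathbb P[|\mathcal C^u|=\infty]$, and let $u_*\in(0,\infty)$ be the critical level. Put
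$$\kappa(u)=(\sqrt u-\sqrt{u_*})^2 .$$
Distances, diameters and the boxes $B(x,r)$, $B_r=B(0,r)$ refer to the sup norm unless stated otherwise, and $\partial$ denotes the inner vertex boundary. Two sites are $*$-adjacent if they are at sup-distance one. Constants $c,C$ may depend on $d$ and on fixed levels.

### 1.1. Previous results

Let $\mathrm{SLU}_L(u)$ be the event that, for every $v\in[0,u]$, any two clusters of $\mathcal V^v\cap B_L$ of diameter at least $L/10$ are connected in $\mathcal V^v\cap B_{2L}$.

**(A)** Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira [4, Theorem 1.2] proved the following. If $u>u_*$, then $\mathbb P[0\leftrightarrow\partial B_L\text{ in }\mathcal V^u]\le Ce^{-L^c}$. If $u<u_*$, then $\mathcal V^u\cap B_L$ has a cluster of diameter at least $L/5$ with probability at least $1-Ce^{-L^c}$.

**(B)** Goswami, Rodriguez and Shulzhenko [5, Theorem 1.1] proved that $\mathbb P[\mathrm{SLU}_L(u)^c]\le Ce^{-L^c}$ for $u<u_*$. Their Section 7 improves this to $Ce^{-cL}$ for $d\ge4$ and to $Ce^{-L/(\log L)^C}$ for $d=3$. Together with [17], their theorem shows that $\theta$ is $C^1$ on $[0,u_*)$.

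**(C)** For $u\ne u_*$, the function $\mathbb P[x\in\mathcal C^u,\ |\mathcal C^u|<\infty]$ decays exponentially if $d\ge4$. If $d=3$, it equals
$$\exp\Big\{-\Big(\frac\pi3\kappa(u)+o(1)\Big)\frac{|x|_2}{\log|x|_2}\Big\}.$$
The upper bounds are [5, Theorem 1.4]; see also [11, 12] for $u>u_*$. The lower bounds are [6, Theorem 1.1].

These estimates measure a cluster by its diameter. For the volume tail, a problem raised in [13], they give $\exp(-cn^{1/d})$, with a logarithmic loss if $d=3$. For level sets of the Gaussian free field, Panagiotis and Severo [10] proved an exponential capacity tail and analyticity. They left open the value of the rate and the case of interlacements.

On the torus, Teixeira and Windisch [18] bounded the largest vacant component by an unspecified power of $\log N$, in a regime that equals $u>u_*$ by [4]. They obtained such a bound for the second largest component when $d\ge5$ and $u$ is small.

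### 1.2. New results

Let $L$ be even. Call $x$ **$L$-regular** for $V\subset\mathbb Z^d$ if

1. $V\cap B(x,L/2)$ has a cluster of diameter at least $L/10$, and
2. any two clusters of $V\cap B(x,L)$ of diameter at least $L/10$ are connected in $V\cap B(x,2L)$.

Define the **defect set**
$$D_L^u=\begin{cases}\{x:\ x\text{ is not $L$-regular for }\mathcal V^v\text{ for some }v\in[0,u]\},&u<u_*,\\ \{x:\ x\leftrightarrow\partial B(x,L)\text{ in }\mathcal V^u\},&u>u_*.\end{cases}$$
Results (A) and (B) give the one-site bound
$$\mathbb P[0\in D^u_L]\le Ce^{-L^c}.\tag{1}$$
We upgrade this to a bound on defect regions of arbitrary shape. Below, $u\in(0,\infty)\setminus\{u_*\}$, and infinite sets have infinite capacity.

**Theorem 1.** Let $0<\varepsilon<\kappa(u)$. For every sufficiently large power of two $L$, there are $c,C>0$ such that for all $t\ge1$,
$$\mathbb P\big[\text{the $*$-component of $0$ in $D_L^u$ has capacity at least }t\big]\le Ce^{-ct}.$$
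If $d=3$, one can take $c=\kappa(u)-\varepsilon$.

**Theorem 2.** Let $I_u=[0,u]$ if $u<u_*$, and $I_u=[u,\infty)$ if $u>u_*$.

(a) For all large $t$,
$$e^{-Ct}\le\mathbb P[t\le\operatorname{cap}(\mathcal C^u)<\infty]\le\mathbb P[\exists v\in I_u:\ t\le\operatorname{cap}(\mathcal C^v)<\infty]\le e^{-ct}.$$
If $d=3$, both probabilities equal $e^{-(\kappa(u)+o(1))t}$.

(b) For all large $n$,
$$e^{-Cn^{1-2/d}}\le\mathbb P[n\le|\mathcal C^u|<\infty]\le\mathbb P[\exists v\in I_u:\ n\le|\mathcal C^v|<\infty]\le e^{-cn^{1-2/d}}.$$

(c) If $d=3$ and $u<u_*$, then
$$\lim_{R\to\infty}\frac{\log R}{R}\log\mathbb P[\mathrm{SLU}_R(u)^c]=-\frac{\pi}{30}\kappa(u).$$

By Lemma 5 below, part (a) contains the upper bounds in (C).

**Theorem 3.** The function $\theta$ is real analytic on $[0,u_*)$, including at $0$. More generally, if $|F(A)|\le C(1+|A|)^C$, then $v\mapsto\mathbb E[F(\mathcal C^v);|\mathcal C^v|<\infty]$ is real analytic on $[0,\infty)\setminus\{u_*\}$.

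Let $\mathcal V_N^u$ be the set of sites of $(\mathbb Z/N\mathbb Z)^d$ not visited in the first $\lfloor uN^d\rfloor$ steps of a simple random walk with uniform starting point.

**Theorem 4.** Let $M_N$ be the volume of the second largest component of $\mathcal V^u_N$ if $u<u_*$, and of the largest if $u>u_*$. With probability tending to one,
$$c(\log N)^{d/(d-2)}\le M_N\le C(\log N)^{d/(d-2)}.$$
If $u<u_*$, the largest component has volume $(\theta(u)+o(1))N^d$ in probability.

We do not identify the capacity rate for $d\ge4$, or the constants in the volume estimates.

### 1.3. Method and inputs

As in Sznitman's work on disconnection [15, 16], we attribute a defect either to an atypical local density of trajectories or to an essentially independent local accident. The obstacle is that there are too many connected sets of capacity $t$ for a union bound. In [10] this is handled by a multiscale coarse graining.

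We show instead that the level sets of the equilibrium measure of a connected set span dyadic trees whose integrated size is $O(t)$. This gives a bound of greedy-lattice-animal type (compare [2]) that holds for all connected sets at once. Chaining and Gaussian concentration then produce the exact rate.

We use (A) and (B) as black boxes, through (1). We use (C) only for the sharp lower bounds in $d=3$. Besides standard potential theory [8] and Gaussian concentration [9], we need three further results.

**(D)** *Isomorphism theorem* [14]. Let $\ell$ be the occupation-time field of continuous-time interlacements at level $u$, with unit jump rate. One can couple $\ell$ with two Gaussian free fields $\varphi,\psi$ so that $\varphi$ is independent of $\ell$ and $2\ell+\varphi^2=(\psi+\sqrt{2u})^2$.

**(E)** *Boundary connectivity* [3, Lemma 2.1], [19]. If $A$ is a nonempty connected subset of a box $\Lambda$ and $E$ is a component of $\Lambda\setminus A$, then the sites of $A$ adjacent to $E$ form a $*$-connected set.

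**(F)** *Torus coupling* [1, Theorem 1.2]. For $\varepsilon,\delta\in(0,1)$, the walk can be coupled with interlacements so that $\mathcal V^{u(1+\varepsilon)}\subset\mathcal V_N^u\subset\mathcal V^{u(1-\varepsilon)}$ inside $[0,(1-\delta)N]^d$, with probability tending to one.

## 2. Equilibrium measures of connected sets

Let $P_x$ be the law of simple random walk, $g$ its Green function, $g_0=g(0,0)$ and $G\mu=\sum_yg(\cdot,y)\mu(y)$. Let $\mathsf Af(x)$ be the average of $f$ over the neighbours of $x$. For finite $K$, let $H_K$ be the entrance time and $e_K$ the equilibrium measure, of total mass $\operatorname{cap}(K)$. The function $h_K=P_\cdot[H_K=\infty]$ satisfies $h_K=1-Ge_K$, and $e_K=\mathsf Ah_K$ on $K$.

Capacity is monotone and subadditive. We have $\operatorname{cap}(\{0\})\le1$, $\operatorname{cap}(B_r)\asymp r^{d-2}$, and
$$\operatorname{cap}(K)\ge \frac{|K|}{\max_{x\in K}\sum_{y\in K}g(x,y)}\ge c|K|^{1-2/d}.\tag{2}$$

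**Lemma 5.** Let $K$ be $*$-connected with Euclidean diameter $r$. Then $\operatorname{cap}(K)\ge cr$ if $d\ge4$, and $\operatorname{cap}(K)\ge(\pi/3-o(1))r/\log r$ if $d=3$. In particular, $\operatorname{cap}(K)\ge c\sqrt r$.

*Proof.* Fix an endpoint of a diameter. For $0\le i\le r/(2d)-1$, choose $x_i\in K$ whose Euclidean distance from it lies in $[2di,2di+d]$. Then $|x_i-x_k|_2\ge2d|i-k|-d$. Hence $\sum_kg(x_i,x_k)$ is bounded if $d\ge4$. If $d=3$, it is at most $(\frac3\pi+o(1))\frac{\log r}{2d}$, since $g(0,x)\sim3/(2\pi|x|_2)$. Apply (2) to $\{x_i\}$. ∎

**Lemma 6.** Let $K$ be finite and $*$-connected.

(a) If $\mathbb Z^d$ is tiled by cubes $Q$ of side $r\le\operatorname{diam}K$, then
$$\sum_Q\max_{y\in Q}e_K(y)\le Cr^{-1/2}\operatorname{cap}(K).$$

(b) If $d=3$, then $\max_ye_K(y)\to0$ as $\operatorname{diam}K\to\infty$, uniformly in $K$.

*Proof.* Fix $y\in K$ and $r\le\operatorname{diam}K$, and put $A=K\cap B(y,r)$. This set contains a $*$-connected set of diameter at least $r/2$.

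(a) Let $\mu$ be the restriction of $e_K$ to $B(y,2r)$, and let $f=1-G(e_K-\mu)=h_K+G\mu$. Then $f$ is nonnegative, harmonic on $B(y,2r)$, and equal to $G\mu$ on $K$. By Harnack's inequality,
$$e_K(y)=\mathsf Ah_K(y)\le \mathsf Af(y)=f(y)\le C\min_Af.$$
Therefore
$$e_K(y)\operatorname{cap}(A)\le C\langle e_A,G\mu\rangle=C\langle Ge_A,\mu\rangle\le Ce_K(B(y,2r)).$$
By Lemma 5, $\operatorname{cap}(A)\ge c\sqrt r$. Sum over one maximizing site $y$ in each cube that meets $K$. The boxes $B(y,2r)$ have bounded overlap, and (a) follows.

(b) Choose a large integer $M$ such that the Green function killed outside $B(y,Mr)$ is at least $c/r$ on $B(y,2r)^2$. By the last-exit decomposition, a walk started in $B(y,2r)$ hits $A$ before leaving $B(y,Mr)$ with probability at least $c\operatorname{cap}(A)/r\ge c/\log r$. Applying this at the successive exits from the boxes $B(y,M^i)$ gives
$$e_K(y)\le\prod_{1\le i\le\log_M\operatorname{diam}K}(1-c/i)\longrightarrow0.\qquad∎$$

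For large $t$, let
$$\mathcal K_t=\{K\ni0:\ K\text{ is $*$-connected and }t\le\operatorname{cap}(K)\le t+1\}.$$
Put $J=\lceil3\log_2t\rceil$. By Lemma 5, every $K\in\mathcal K_t$ lies in $\Omega=[-2^J,2^J)^d$. For $j\le J$, let $\mathcal D_j$ be the set of dyadic cubes of side $2^j$ in $\Omega$, and let $\mathcal D_{J+1}=\{\Omega\}$. These cubes form a $2^d$-ary tree.

For $X=(X_Q)_{Q\in\mathcal D_j}$, define
$$\|X\|=\max_{K\in\mathcal K_t}\sum_{Q\in\mathcal D_j}e_K(Q)|X_Q|,\qquad m_j=\max_{K\in\mathcal K_t}\max_{Q\in\mathcal D_j}e_K(Q).$$
The inequality $e_K(Q)\le\operatorname{cap}(Q)$ and Lemma 6(b) give
$$m_j\le\min(C2^{j(d-2)},\,t+1),\qquad \lim_{t\to\infty}m_j=0\ \text{ for fixed $j$ if }d=3.\tag{3}$$
Call a family of events $E_t$ **negligible** if $\limsup_{t\to\infty} t^{-1}\log\mathbb P[E_t]$ is negative, and equals $-\infty$ when $d=3$.

**Proposition 7.** Let $1\le j\le J$, and let $(X_Q)_{Q\in\mathcal D_j}$ be nonnegative random variables such that
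$$\mathbb E\exp\Big(\sum_{Q\in S}X_Q\Big)\le e^{|S|}\quad\text{for all }S\subset\mathcal D_j.\tag{4}$$
Then there is a random variable $W\ge0$ with $\mathbb Ee^W\le2$ such that
$$\|X\|\le Cjt+m_j(W+C\log t),$$
where $C$ depends only on $d$. In particular, for fixed $j$, the event $\{\|X\|>(C+1)jt\}$ is negligible.

*Proof.* For $S\subset\mathcal D_j$, let $T(S)$ consist of the cubes of $S$ and all their ancestors. This is a rooted subtree that determines $S$, so at most $C^n$ sets $S$ have $|T(S)|=n$. Set
$$W=\max_{S\subset\mathcal D_j}\Big(\sum_{Q\in S}X_Q-b|T(S)|\Big).$$
The empty set shows that $W\ge0$. For a large constant $b=b(d)$, we have $\mathbb Ee^W\le1+\sum_{n\ge1}(Ce^{1-b})^n\le2$.

Fix $K\in\mathcal K_t$ and put $S_s=\{Q\in\mathcal D_j:e_K(Q)>s\}$. Then
$$\sum_Qe_K(Q)X_Q=\int_0^{m_j}\sum_{Q\in S_s}X_Q\,ds\le m_jW+b\int_0^\infty|T(S_s)|\,ds,$$
and
$$\int_0^\infty|T(S_s)|\,ds=\sum_{i=j}^{J+1}a_i,\qquad a_i=\sum_{Q'\in\mathcal D_i}\ \max_{Q\in\mathcal D_j,\,Q\subset Q'}e_K(Q).$$
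If $2^i\le\operatorname{diam}K$, Lemma 6(a) gives $a_i\le(t+1)\min(1,C2^{jd-i/2})$. These terms sum to at most $Cjt$. If $2^i>\operatorname{diam}K$, then $K$ meets at most $2^d$ cubes of $\mathcal D_i$, so $a_i\le2^dm_j$. There are at most $C\log t$ such terms.

This proves the bound. The last assertion follows from (3) and Markov's inequality for $e^W$. ∎

## 3. Occupation times along connected sets

For a function $f$ and a cube $Q$, let $f_Q$ and $\sigma_Q(f)$ be the mean and standard deviation of $f$ under the uniform measure on $Q$. Let $\ell$ be as in (D).

**Proposition 8.** Let $\eta>0$. For every sufficiently large $j$ and every $a>0$,
$$\limsup_{t\to\infty}\frac1t\log\mathbb P\Big[\big\|(\sqrt{\ell_Q}-\sqrt u)_{Q\in\mathcal D_j}\big\|>(a+\eta)t\Big]$$
is negative. If $d=3$, it is at most $-a^2$.

*Proof.* Let $\mathcal E(f)=\frac1{2d}\sum(f(x)-f(y))^2$, summed over unoriented edges, and let $\mathcal E_Q$ be the same sum over edges inside $Q$. Suppose that $F$ depends on finitely many coordinates and that $|F(\psi+f)-F(\psi)|\le\rho\,\mathcal E(f)^{1/2}$ for all finitely supported $f$. Gaussian concentration states that
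$$\mathbb Ee^{\lambda(F-\mathbb EF)}\le e^{\lambda^2\rho^2/2},\qquad \mathbb P[F>\mathbb EF+s]\le e^{-s^2/(2\rho^2)}.\tag{5}$$

Write $\hat Q$ for the parent of $Q$. Suppose that functions $F_Q\ge0$, $Q\in\mathcal D_i$, satisfy
$$\mathbb EF_Q(\psi)\le\rho,\qquad|F_Q(\psi+f)-F_Q(\psi)|\le\rho\,\mathcal E_{\hat Q}(f)^{1/2}.\tag{6}$$
By Cauchy–Schwarz, $\sum_{Q\in S}F_Q$ has Lipschitz constant at most $\rho(2^d|S|)^{1/2}$. So by (5), the family $cF_Q(\psi)/\rho$ satisfies (4) for some $c=c(d)>0$.

For $Q\in\mathcal D_i$, the Poincaré inequality and the decay of $g$ give
$$\sigma_Q(f)^2\le C2^{-i(d-2)}\mathcal E_Q(f),\qquad\mathbb E[(\psi_Q)^2]+\operatorname{Var}((\psi^2)_Q)\le C2^{-i(d-2)}.\tag{7}$$

*Step 1: reduction to the free field.* Averaging (D) over $Q\in\mathcal D_j$ gives
$$2\ell_Q=(\psi_Q+\sqrt{2u})^2+\sigma_Q(\psi)^2-(\varphi^2)_Q.$$
Put $\alpha_Q=|\sigma_Q(\psi)^2-g_0|^{1/2}$ and $\beta_Q=|(\varphi^2)_Q-g_0|^{1/2}$. Then
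$$\sqrt2\,|\sqrt{\ell_Q}-\sqrt u|\le|\psi_Q|+\alpha_Q+\beta_Q.$$
By (7), $\mathbb E\beta_Q\le\eta/8$ for large $j$.

Choose, as a function of $\ell$, a set $K$ attaining the maximum in the statement. Since $\varphi$ is independent of $\ell$, Markov's inequality shows that $\sum_Qe_K(Q)\beta_Q\le\eta t/2$ with conditional probability at least $1/2$. The probability in the statement is therefore at most
$$2\,\mathbb P\big[Z+\|\alpha\|>\sqrt2\,at+\eta t/2\big],\qquad Z=\|(\psi_Q)_{Q\in\mathcal D_j}\|.\tag{8}$$

*Step 2: the term $\alpha$.* Let $Y_Q=|\sigma_Q(\psi)-\sqrt{g_0}|$. Since $Y_Q\le\alpha_Q^2/\sqrt{g_0}$ and $\sigma_Q$ is a seminorm, (7) shows that $Y_Q$ satisfies (6) with $\rho=C2^{-j/2}$. By Proposition 7, $\|Y\|\le Cj2^{-j/2}t$ outside a negligible event. Also
$$\alpha_Q\le(Y_Q^2+2\sqrt{g_0}\,Y_Q)^{1/2}\le\eta/16+C_\eta Y_Q.$$
Thus for large $j$, the event $\{\|\alpha\|>\eta t/4\}$ is negligible.

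*Step 3: the mean of $Z$.* For $j\le i<J$, let $\xi^{(i)}=(|\psi_Q-\psi_{\hat Q}|)_{Q\in\mathcal D_i}$. Since $|f_Q-f_{\hat Q}|\le2^{d/2}\sigma_{\hat Q}(f)$, this family satisfies (6) with $\rho=C2^{-i(d-2)/2}$. By (3), $m_i\le C2^{i(d-2)/2}\sqrt t$. Proposition 7 then gives
$$\mathbb E\|\xi^{(i)}\|\le Ci2^{-i/2}t+C\sqrt t\log t.$$
Telescoping along the ancestors of each cube, we obtain
$$\mathbb EZ\le\sum_{i=j}^{J-1}\mathbb E\|\xi^{(i)}\|+(t+1)\sum_{Q\in\mathcal D_J}\mathbb E|\psi_Q|\le Cj2^{-j/2}t+C\sqrt t\log^2t.$$
This is at most $\eta t/4$ if first $j$ and then $t$ are large.

*Step 4: the Lipschitz constant of $Z$.* For $x\in Q\in\mathcal D_j$, we have $|f_Q|\le|f(x)|+C_j\mathcal E_Q(f)^{1/2}$. Moreover,
$$\langle e_K,|f|\rangle=\mathcal E(Ge_K,|f|)\le\operatorname{cap}(K)^{1/2}\mathcal E(f)^{1/2},\qquad \sum_Qe_K(Q)^2\le m_j\operatorname{cap}(K).$$
So the seminorm $Z$ has Lipschitz constant at most $\sqrt{t+1}\,(1+C_j\sqrt{m_j})$. By (5),
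$$\mathbb P[Z>\mathbb EZ+\sqrt2\,at]\le\exp\Big\{-\frac{a^2t^2}{(t+1)(1+C_j\sqrt{m_j})^2}\Big\}.$$
Combine this with (3), (8), and Steps 2 and 3. ∎

## 4. Local defects and the proof of Theorem 1

Regularity is not a monotone property of the vacant set. We therefore compare excursions with independent walks through a bound on densities, which applies to all events. This is possible because we separate the boxes by a large power of their size.

Let $\Lambda=B(x,r)$ and $U=B(x,r^{2d})$, with $r$ large. The next lemma is a version of an entrance estimate in [16].

**Lemma 9.** Let $h\ge0$ vanish on $\Lambda$ and be harmonic on $U\setminus\Lambda$. There is $\gamma\ge0$ such that $\mathsf Ah(y)=\gamma(1+O(r^{1-d}))e_\Lambda(y)$ for all $y\in\Lambda$, uniformly in $h$.

*Proof.* Let $f$ be harmonic in $U$ and equal to $h$ outside $U$, and put $\gamma=f(x)$. By Harnack's inequality and the gradient estimate, $f=\gamma(1+O(r^{-d}))$ on $B(x,r^d)$. The maximum principle gives $0\le f-h\le(1-h_\Lambda)\max_\Lambda f$.

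On $\partial B(x,r^d)$ we have $1-h_\Lambda\le Cr^{1-d}$, and hence $h=\gamma(1+O(r^{1-d}))h_\Lambda$. Both $h$ and $h_\Lambda$ vanish on $\Lambda$, so this comparison extends to all of $B(x,r^d)$ by the maximum principle. Now apply $\mathsf A$. ∎

An *excursion* runs from an entrance into $\Lambda$ to the next exit from $U$. Its *profile* is the vector in $[0,\infty)^\Lambda$ of times spent at the sites of $\Lambda$. We order the interlacement excursions, of all labels, first by label and then by time. Let $\pi$ be the law of the occupation vector in $\Lambda$ of a walk started from $e_\Lambda/\operatorname{cap}(\Lambda)$ and run forever.

**Lemma 10.** Fix $M$. Let $r$ be large and $k\le Mr^{d-2}$. Let $(\Lambda_i,U_i)$, $i\le m$, be translates of $(\Lambda,U)$, with the $U_i$ at mutual distance at least $2$. Then the joint law of the profiles of the first $k$ excursions in each $\Lambda_i$ is at most $2^m\pi^{\otimes km}$.

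The same holds, with $m=1$, for a walk started outside $U$ on a torus of side $N\ge4r^{2d}$.

*Proof.* Let $\Sigma=\bigcup_i\Lambda_i$. The trajectories that hit $\Sigma$, followed from their first entrance, are independent walks started from $e_\Sigma/\operatorname{cap}(\Sigma)$. Reveal their excursions in order. If one ends at $z$, the next starts at $y\in\Sigma$ with probability $\mathsf Ah(y)$, where
$$h=g_{\Sigma^c}(z,\cdot)+\frac{h_\Sigma(z)}{\operatorname{cap}(\Sigma)}\,h_\Sigma$$
and $g_{\Sigma^c}$ is the Green function killed on $\Sigma$. For the first excursion take $h=h_\Sigma/\operatorname{cap}(\Sigma)$. On the torus, only the killed Green function appears.

Since $z\notin\bigcup_iU_i$, Lemma 9 applies in each box. Also, a walk on $\mathbb Z^d$ that has left $U_i$ returns to $\Lambda_i$ with probability at most $Cr^{1-d}$. So, given the past and the index of the next box, the law of the next profile is at most $(1+\delta)\pi$, with $\delta=Cr^{1-d}$.

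Fix sets $E_{i,l}$ of positive $\pi$-measure, for $i\le m$ and $l\le k$. When the $l$-th excursion in $\Lambda_i$ is revealed, multiply a running product by
$$\frac{\mathbf 1\{\text{its profile lies in }E_{i,l}\}}{(1+\delta)\pi(E_{i,l})}.$$
The product is a nonnegative supermartingale, and all $km$ excursions eventually occur. By Fatou's lemma, the joint law is at most $(1+\delta)^{km}\pi^{\otimes km}$ on product sets. The case of $\pi$-null factors is immediate from the conditional bound. The monotone class theorem extends the inequality to all measurable sets. Finally, $(1+\delta)^k\le2$ for large $r$. ∎

Given a sequence of profiles, let $V_i\subset\Lambda$ be the zero set of the sum of the first $i$. Under the product law, $(\mathcal V^v\cap\Lambda)_{v\ge0}$ has the law of $(V_{N_v})_{v\ge0}$, where $(N_v)$ is an independent Poisson process of rate $\operatorname{cap}(\Lambda)$.

Fix $w_1>0$ and let $k=\lfloor w_1\operatorname{cap}(\Lambda)\rfloor$. Under the product law, each of the following holds outside an event of probability $Ce^{-cr}$.

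* **(P1)** For fixed $w_2>w_1$, every $V_i$ with $i\le k$ equals $V_{N_v}$ for some $v\le w_2$. For fixed $w_2<w_1$, we have $V_k\subset V_{N_{w_2}}$.
* **(P2)** For a given $Q\subset\Lambda$ with $|Q|\ge c|\Lambda|$, the average over $Q$ of the sum of the first $k$ profiles is within a prescribed positive distance of $w_1$.

Here (P1) is a Poisson tail bound. For (P2), the $Q$-average of one profile, multiplied by $\operatorname{cap}(\Lambda)$, has mean one. It has a uniformly exponential tail by the Markov property, because the expected time spent in $\Lambda$ is at most $Cr^2$ from any starting point. Bernstein's inequality gives (P2).

Fix $w$ strictly between $u$ and $u_*$, and let $L=2^j$. Call a dyadic cube $Q$ of side $L$ **anomalous** if
$$Q\cap D_L^u\ne\emptyset\quad\text{and}\quad|\sqrt{\ell_Q}-\sqrt u|<|\sqrt w-\sqrt u|.$$

**Lemma 11.** For large $L$, any $m$ such cubes at mutual distance at least $L^{3d}$ are all anomalous with probability at most $(Ce^{-L^c})^m$.

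*Proof.* Attach to each $Q$ the box $\Lambda$ of radius $r=3L$ about its lowest corner. It contains $B(x,2L)$ for every $x\in Q$, and the boxes are separated as required in Lemma 10. Choose $w_1,w_2$ so that $u,w,w_1,w_2,u_*$ is strictly monotone. Let $k=\lfloor w_1\operatorname{cap}(\Lambda)\rfloor$, and let $\bar\ell$ be the $Q$-average of the sum of the first $k$ profiles.

Suppose that $u<u_*$ and $Q$ is anomalous, so that $\ell_Q<w$. If at least $k$ excursions have label at most $u$, then $\bar\ell<w$. Otherwise, some $x\in Q$ is not $L$-regular for some $V_i$ with $i\le k$.

Suppose that $u>u_*$ and $Q$ is anomalous, so that $\ell_Q>w$. If at most $k$ excursions have label at most $u$, then $\bar\ell>w$. Otherwise, some $x\in Q$ is connected to $\partial B(x,L)$ in $V_k$.

In each case, the union of the two conclusions is an event that depends only on the first $k$ profiles. By (P1), (P2) and (1), its probability under the product law is at most
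$$Ce^{-cL}+L^d\,\mathbb P[0\in D_L^{w_2}]\le Ce^{-L^{c'}}.$$
Apply Lemma 10. ∎

**Proof of Theorem 1.** Call a dyadic cube $Q'$ of side $L^{3d}$ *marked* if it contains an anomalous cube, and let $\chi_{Q'}$ be the indicator of this event. Any family $S$ of such cubes contains at least $2^{-d}|S|$ cubes at mutual distance at least $L^{3d}$. By Lemma 11 and a union bound over the choice of subcubes, for large $L$,
$$\mathbb P[\text{all cubes of }S\text{ are marked}]\le e^{-\lambda|S|},\qquad\lambda=L^{c}.$$
Expanding the product $\prod_{Q'\in S}(1+e^\lambda\chi_{Q'})$ shows that $\mathbb E\exp(\lambda\sum_S\chi_{Q'})\le2^{|S|}$. So Proposition 7 applies to $\lambda\chi$ at level $3dj$. Since $j/\lambda\to0$, for any $\eta>0$ and all large $j$, the event $\{\|\chi\|>\eta t\}$ is negligible.

Suppose the $*$-component of $0$ in $D_L^u$ has capacity at least $t$. Growing it from $0$ one site at a time, we find $K\in\mathcal K_t$ with $K\subset D_L^u$. If $\|\chi\|\le\eta t$, the non-anomalous cubes carry $e_K$-mass at least $(1-\eta)t$. Hence
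$$\big\|(\sqrt{\ell_Q}-\sqrt u)_{Q\in\mathcal D_j}\big\|\ge(1-\eta)|\sqrt w-\sqrt u|\,t.$$
Apply Proposition 8 with $a=(1-\eta)|\sqrt w-\sqrt u|-2\eta$. If $w$ is close to $u_*$ and $\eta$ is small, then $a>0$ and $a^2>\kappa(u)-\varepsilon$. ∎

## 5. Proof of Theorem 2

### 5.1. Two deterministic facts

**Lemma 12.** Let $\Gamma$ be a connected set of $L$-regular sites for $V$. Then some cluster of $V\cap(\Gamma+B_{2L})$ meets every box $B(x,L/2)$, $x\in\Gamma$, and meets every connected $F\subset V$ with $\operatorname{diam}F\ge L/10$ and $F\cap\Gamma\ne\emptyset$.

*Proof.* For $x\in\Gamma$, choose a cluster $E_x$ as in condition 1 of regularity. If $x,y\in\Gamma$ are adjacent, then $E_x,E_y\subset B(x,L)$, so condition 2 connects them in $V\cap B(x,2L)$. If $x\in F\cap\Gamma$, the cluster of $x$ in $V\cap B(x,L)$ has diameter at least $L/10$, so it is likewise connected to $E_x$. ∎

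**Lemma 13.** Let $F_1,F_2$ be nonempty connected subsets of a box $\Lambda$. If a set $D$ meets every path in $\Lambda$ from $F_1$ to $F_2$, then so does some $*$-connected $S\subset D\cap\Lambda$.

*Proof.* Let $A$ consist of $F_1$, the components of $\Lambda\setminus D$ that meet $F_1$, and the neighbours in $\Lambda$ of those components. Then $A$ is connected. A site of $A\setminus D$ is not in $F_2$ and has no neighbour in $\Lambda\setminus A$.

For $z\in F_2\cap A$, put $S_z=\{z\}$. For $z\in F_2\setminus A$, let $S_z$ be the set of sites of $A$ adjacent to the component of $z$ in $\Lambda\setminus A$. Each $S_z$ lies in $D$, is $*$-connected by (E), and meets every path in $\Lambda$ from $z$ to $F_1$. For adjacent $z,z'\in F_2$, the sets $S_z$ and $S_{z'}$ intersect or are adjacent. Take $S=\bigcup_{z\in F_2}S_z$. ∎

### 5.2. Upper bounds

Fix $L$ as in Theorem 1. Write $D=D_L^u$, and let $q(t)\le Ce^{-c_1t}$ be the probability in that theorem.

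If $u>u_*$, a cluster $\mathcal C^v$ with $v\ge u$ and diameter at least $2L$ lies in $D$. This gives the upper bounds in (a).

Let $u<u_*$. Suppose that a finite connected set $F\ni0$ meets no infinite component of $\mathbb Z^d\setminus D$. Then $D$ separates $F$ from the boundary of a large box. By Lemma 13, so does a finite $*$-connected set $S\subset D$.

A walk from far away cannot hit $F$ without hitting $S$, so $\operatorname{cap}(S)\ge\operatorname{cap}(F)$. Also, $S$ meets both closed halves of the first coordinate axis. So it contains a point $(k,0,\dots,0)$ with $0\le k\le\operatorname{diam}S$. By Lemma 5 and translation invariance,
$$\mathbb P[\text{there is such an $F$ with }\operatorname{cap}(F)\ge t]\le\sum_{k\ge0}q\big(\max(t,c\sqrt k)\big)\le Ct^2e^{-c_1t}.\tag{9}$$
By Lemma 12, any finite cluster $\mathcal C^v$ with $v\le u$ and diameter at least $L/10$ is such a set $F$. This proves the upper bounds in (a). The upper bound in (b) follows from (2).

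If $B_r$ meets no infinite cluster of $\mathcal V^u$, Lemma 12 shows that $F=B_{r-L}$ is also such a set. So (9) gives
$$\mathbb P[B_r\not\leftrightarrow\infty\text{ in }\mathcal V^u]\le Ce^{-cr^{d-2}}.\tag{10}$$

Now let $d=3$ and $R\ge2L$, and suppose that clusters $F_1,F_2$ witness the failure of $\mathrm{SLU}_R(u)$. By Lemma 12, $D$ meets every path between them in $B_R$. Let $S$ be given by Lemma 13.

We claim that $\operatorname{diam}S\ge R/10$. Otherwise, the complement in $B_R$ of the bounding box of $S$ would be connected and would meet both $F_1$ and $F_2$, which is impossible. Lemma 5 now gives
$$\mathbb P[\mathrm{SLU}_R(u)^c]\le|B_R|\;q\Big(\Big(\frac\pi{30}-o(1)\Big)\frac R{\log R}\Big).$$
Letting $\varepsilon\to0$ in Theorem 1 proves the upper bound in (c).

### 5.3. Lower bounds

In $d=3$, the sharp lower bound in (a) follows from (C) and Lemma 5.

For (c), take $x=(\lceil R/10\rceil,0,0)$. If $x\in\mathcal C^u$, $|\mathcal C^u|<\infty$ and $B_{R/2}\leftrightarrow\infty$ in $\mathcal V^u$, then $\mathrm{SLU}_R(u)$ fails. So (C) and (10) give the lower bound in (c).

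For the remaining bounds we condition on the number of trajectories hitting a finite set $K$. This shows that the probability of any property of $\mathcal V^v\cap K$ has the form
$$p(v)=e^{-v\operatorname{cap}(K)}\sum_{k\ge0}b_k\frac{(v\operatorname{cap}(K))^k}{k!},\qquad b_k\in[0,1].\tag{11}$$
The next lemma, with $u_1=u_2=u$, completes the proof of (a) and (b).

**Lemma 14.** Let $0<u_1\le u_2$. For large $R$,
$$\mathbb P[B_R\subset\mathcal V^{u_2},\ B_R\not\leftrightarrow\partial B_{5R}\text{ in }\mathcal V^{u_1}]\ge e^{-CR^{d-2}}.$$

*Proof.* Let $p(w)$ be this probability when $u_1=u_2=w$. We first treat one large value of $w$. Conditionally on $B_R\subset\mathcal V^w$, the trajectories form the Poisson process restricted to those that avoid $B_R$.

Let $x\in\partial B_{4R}$, $r=\lfloor R^{1/3}\rfloor$ and $\Lambda=B(x,r)$. The *middle piece* of a trajectory is its part between its first and last visits to $\Lambda$. Given this piece, the two ends are independent walks conditioned not to return to $\Lambda$. Each end avoids $B_R$ with probability at least some $c_0>0$, because a walk leaving $B(x,R)$ then avoids $\Lambda\cup B_R$ with probability at least $c_0$.

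Take $w=2u_*/c_0^2$. Under the conditioning, the middle pieces dominate the Poisson process of those middle pieces at level $2u_*$ that stay in $B(x,R)$. The latter has the law of the process at level $2u_*$, conditioned on no middle piece leaving $B(x,R)$. That event has probability at least $\exp(-C(r^2/R)^{d-2})\ge1/2$. By (A),
$$\mathbb P[x\leftrightarrow\partial\Lambda\text{ in }\mathcal V^w\mid B_R\subset\mathcal V^w]\le Ce^{-r^c}.$$
A union bound over $x$ gives $p(w)\ge\frac12e^{-w\operatorname{cap}(B_R)}$.

By Cauchy–Schwarz in (11),
$$p(w)^2\le p(u_1)\exp\{\operatorname{cap}(B_{5R})(w-u_1)^2/u_1\}.$$
Finally, the trajectories with labels in $(u_1,u_2]$ avoid $B_R$, independently, with probability $e^{-(u_2-u_1)\operatorname{cap}(B_R)}$. ∎

## 6. Proof of Theorem 3

We follow the series method of Kesten [7], grouping clusters by capacity as in [10]. Formula (11) takes the place of the Cameron–Martin formula.

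For finite $A$, possibly empty, the event $\{\mathcal C^v=A\}$ depends only on the set $K$ consisting of $A$, its neighbours and the origin. We have $\operatorname{cap}(K)\le(2d+1)\operatorname{cap}(A)+1$. By (11), $p_A(v)=\mathbb P[\mathcal C^v=A]$ extends to an entire function with
$$|p_A(z)|\le e^{(|z|-\operatorname{Re}z)\operatorname{cap}(K)}\,p_A(|z|).$$

Let $I$ be a compact interval in $[0,\infty)\setminus\{u_*\}$. For $|z|\in I$, Theorem 2(a) and (2) give
$$\sum_{A:\ n\le\operatorname{cap}(A)<n+1}|F(A)p_A(z)|\le C(n+1)^C\exp\{-cn+C(n+1)(|z|-\operatorname{Re}z)\}.$$
So for small $\eta>0$, the series $\sum_AF(A)p_A(z)$ converges uniformly on $\{|z|\in I,\ |z|-\operatorname{Re}z\le\eta\}$. This set is a complex neighbourhood of every point in the interior of $I$ relative to $[0,\infty)$, which proves analyticity. The choice $F=1$ gives $1-\theta$. ∎

## 7. Proof of Theorem 4

Let $X$ be the walk on the torus, and put $T=\lfloor uN^d\rfloor$. Our bounds hold simultaneously at all lower levels, so they transfer to the torus without any monotonicity assumption.

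**Lemma 15.** Let $u<u'$, $\Lambda=B(x,r)$ and $U=B(x,r^{2d})$, with $r$ large and $4r^{2d}\le N$. For every family $\mathcal A$ of subsets of $\Lambda$ and every starting point $z\notin U$,
$$P_z[\mathcal V_N^u\cap\Lambda\in\mathcal A,\ X_T\notin U]\le2\,\mathbb P[\exists v\le u':\ \mathcal V^v\cap\Lambda\in\mathcal A]+Ce^{-cr}.$$

*Proof.* Give the walk independent mean-one exponential holding times, and call the resulting process $\bar X$. Choose $u<v_1<v_2<w_1<u'$. The $T$-th jump occurs before time $v_1N^d$, except with probability $Ce^{-cN^d}$. Let $\tau$ be the time spent in $\Lambda$ up to time $v_1N^d$. We first show that
$$P_z[\tau>v_2|\Lambda|]\le Ce^{-cr}.\tag{12}$$

By Fourier expansion, the heat kernel satisfies $|p_s(y,y')-N^{-d}|\le Cs^{-d/2}$. So
$$f(y)=\int_0^\infty\big(P_y[\bar X_s\in\Lambda]-|\Lambda|N^{-d}\big)\,ds$$
satisfies $|f|\le Cr^2$ and $f-\mathsf Af=\mathbf 1_\Lambda-|\Lambda|N^{-d}$. Take $\lambda=c\eta r^{-2}$, so that $h=1+\lambda f$ has values in $[1-\eta,1+\eta]$. The process
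$$h(\bar X_s)\exp\int_0^s\frac{h-\mathsf Ah}{h}(\bar X_{s'})\,ds'$$
is a martingale. Hence
$$E_z\exp\Big\{\lambda\Big(\frac{\tau}{1+\eta}-\frac{v_1|\Lambda|}{1-\eta}\Big)\Big\}\le\frac{1+\eta}{1-\eta}.$$
For small $\eta$, Markov's inequality gives (12).

Let $k=\lfloor w_1\operatorname{cap}(\Lambda)\rfloor$. By (P2) and Lemma 10, the first $k$ excursions spend more than $v_2|\Lambda|$ time in $\Lambda$, except with probability $Ce^{-cr}$. So, up to an error of that size, at most $k$ excursions start by step $T$. If $X_T\notin U$, all of them are complete, and $\mathcal V_N^u\cap\Lambda=V_i$ for some $i\le k$. Lemma 10 and (P1) finish the proof. ∎

Put $n=\lceil C_0(\log N)^{d/(d-2)}\rceil$, with $C_0$ large.

**Upper bound for $u>u_*$.** A component with at least $n$ sites contains a connected set of $n$ sites. This set lies in one of a bounded number of fixed translates of $[0,N/2]^d$. In each translate apply (F) with $u(1-\varepsilon)>u_*$, then Theorem 2(b) and a union bound over sites.

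**Upper bound for $u<u_*$.** Fix $u'\in(u,u_*)$. Lemma 15 does not apply close to the endpoints of the walk, so we use a second, smaller scale there. Let
$$L_1=2\lceil(\log N)^b\rceil,\qquad L_2=2\lceil(\log N)^{1/(4d^2)}\rceil,\qquad s_i=(2L_i)^{2d},$$
with $b$ large. For large $N$ we have $|B_{s_2}|<n<L_1$. Let $O$ be the set of sites at distance greater than $s_1$ from both $X_0$ and $X_T$. With probability tending to one, the following hold.

1. The distance between $X_0$ and $X_T$ exceeds $10s_1$.
2. Every $x\in O$ is $L_1$-regular for $\mathcal V_N^u$, and lies in no component with more than $n$ sites and diameter less than $L_1$.
3. Every site at distance in $(s_2,3s_1]$ from $X_0$ or from $X_T$ is $L_2$-regular for $\mathcal V_N^u$.

Item 1 holds because the transition probabilities at time $T$ are $O(N^{-d})$. For item 2, use Lemma 15 with $r=2L_1$. By (1) and Theorem 2(b), the failure probability at each site is $o(N^{-d})$.

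For item 3, condition on $X_0$ and use Lemma 15 with $r=2L_2$. There are at most $(\log N)^C$ sites in the annulus about $X_0$. For each of them, the probability that it is irregular while item 1 holds is at most $Ce^{-L_2^c}$. Time reversal handles $X_T$.

Assume items 1–3, and let $F$ be a component with more than $n$ sites. Suppose that $F$ misses $O$, say $F\subset B(X_0,s_1)$. Since $|F|>|B_{s_2}|$, it meets the annulus about $X_0$ in item 3 and has diameter at least $L_2$. By Lemma 12, it comes within $L_2/2$ of every site of that annulus. This contradicts $F\subset B(X_0,s_1)$.

So $F$ meets $O$, and by item 2 its diameter is at least $L_1$. The set $O$ is connected, so Lemma 12 shows that there is at most one such $F$. Hence $M_N\le n$.

**Density of the giant component.** Fix $k$. By (F), the ergodic theorem and the continuity in (11), the proportion of sites in components of volume greater than $k$ tends in probability to $\mathbb P[|\mathcal C^u|>k]$. By Lemma 15 with $r=2L_1$ and Theorem 2(b), the expected proportion in components of volume in $(k,n]$ is at most $Ce^{-ck^{1-2/d}}+o(1)$. Letting $k\to\infty$, the proportion in components of volume greater than $n$ tends to $\theta(u)$. We have just shown that there is at most one such component.

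**Lower bound.** Take $u_1=u/2$, $u_2=3u/2$ and $R=\lfloor c(\log N)^{1/(d-2)}\rfloor$. Choose $c$ so small that the event of Lemma 14 has probability $p\ge N^{-1/10}$. Consider its translates at $\lfloor N^{1/4}\rfloor$ sites of $[N/8,3N/8]^d$ at mutual distance at least $\sqrt N$.

For two of these sites, the probability that some trajectory of label at most $u_2$ hits both boxes of radius $5R$ is at most $CR^{2(d-2)}N^{-1/2}$. Deleting such trajectories makes the two events independent. So their covariance is at most $C(\log N)^2N^{-1/2}=o(p^2)$.

Since $N^{1/4}p\to\infty$, Chebyshev's inequality shows that at least two of the events occur with probability tending to one. Under the coupling (F) with $\varepsilon=1/2$, they give two distinct components of $\mathcal V_N^u$, each with at least $|B_R|\ge c(\log N)^{d/(d-2)}$ sites. ∎
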